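\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,url}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{war}[thm]{Warning}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\mean}{mean}

\begin{document}

\title[The Haagerup Property in dimension 1]{Failure of the Haagerup Property for piecewise affine and smooth groups in dimension 1}
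\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Haagerup Property is a strong negation of Kazhdan's Property~T. We prove that it fails for the groups of piecewise affine homeomorphisms and of $C^\infty$ diffeomorphisms of the interval or the circle, although these groups have no infinite subgroup with Property~T. It already fails for Stein's finitely presented group $F_{2,3}$, in which we determine all subsets with relative Property~T. The main tools are partial actions, a maximal inequality in $C^*$-algebras, and the recursion recently used to prove that Thompson's group $F$ is not amenable.
\end{abstract}
\maketitle

\section{Introduction}

Using partial actions, Cornulier \cite{CFW,Cmain} proved that groups of piecewise affine or piecewise homographic transformations in dimension~1 have no infinite subgroup with Kazhdan's Property~T. Navas \cite{Nav} had obtained the same conclusion for sufficiently smooth diffeomorphisms of the circle. Both results would be explained if these groups had the Haagerup Property. We show that they do not. We first present the groups, and then the properties involved.

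\subsection{Piecewise and smooth groups}

All groups are considered as discrete groups. Let $\PL([0,1])$ be the group of increasing piecewise affine homeomorphisms of $[0,1]$, with finitely many breakpoints. Let $\Diff_c^\infty(\R)$ be the group of compactly supported $C^\infty$ diffeomorphisms of the line. They are related to several well-studied groups:
\begin{itemize}
\item For a subgroup $P$ of $\Q_{>0}$, let $F_P\subset\PL([0,1])$ consist of the elements with slopes in $P$ and breakpoints in the ring $\Z[P]$, and let $T_P$ be its analogue on the circle $\R/\Z$ (whose elements are required to preserve $\Z[P]/\Z$). These groups were studied by Bieri and Strebel \cite{BiS} and by Stein \cite{Ste}. For $P=\langle 2\rangle$ they are Thompson's groups $F$ and $T$. For $P=\langle 2,3\rangle$ they are denoted by $F_{2,3}$ and $T_{2,3}$; these are finitely presented \cite{Ste}.
\item The group $\PL([0,1])$ has no non-abelian free subgroup \cite{BrS}. It lies in Monod's group of piecewise homographic homeomorphisms of the line \cite{Mon}, and in the groups of possibly discontinuous piecewise affine or piecewise homographic transformations considered in \cite{CFW}.
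\item The group $\Diff_c^\infty(\R)$ embeds into $\Diff^r([0,1])$ and into $\Diff^r(\R/\Z)$ for every $r\le\infty$.
\end{itemize}

\subsection{Rigid subsets and the Haagerup Property}

A group has the Haagerup Property if the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity. For a countable group this amounts to the existence of a metrically proper isometric action on a Hilbert space; see \cite{CCJJV}.

A subset $X$ of a group $\Gamma$ has relative Property~T \cite{Crel} if for every $\eps>0$ there are a finite subset $\Sigma\subset\Gamma$ and $\delta>0$ with the following property: in every unitary representation of $\Gamma$, a unit vector moved at most $\delta$ by each element of $\Sigma$ is moved at most $\eps$ by each element of $X$. For short, we then call $X$ \emph{rigid}. Finite unions, products and inverses of rigid subsets are rigid, and a rigid subset remains rigid in any larger group. We also use the following facts from \cite{Crel}:
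\begin{itemize}
\item in a group with the Haagerup Property, rigid subsets are finite;
\item conditionally negative definite functions are bounded on rigid subsets;
\item a rigid subset is already rigid in some finitely generated subgroup.
\end{itemize}

The group of all homeomorphisms of the interval does not have the Haagerup Property, because it contains $L\ltimes\Z^2$ for a free subgroup $L$ of finite index in $\mathrm{SL}_2(\Z)$; see \cite[\S 1]{NavQ}. This argument is available neither in the smooth nor in the piecewise affine setting, where the known results point the other way. Besides \cite{Nav,CFW,Cmain} and the work of Lodha, Matte Bon and Triestino \cite{LMT}, there is Farley's theorem \cite{Far1} that Thompson's groups $F$, $T$ and $V$ have the Haagerup Property, and the theorem of Guentner, Higson and Weinberger \cite{GHW} that countable subgroups of $\mathrm{SL}_2(\R)$ have it. We refer to \cite[\S 5.2]{NavB} for the context in the smooth case. To our knowledge, the Haagerup Property had been decided for none of $\Diff^\infty(\R/\Z)$, $\PL([0,1])$ and $F_{2,3}$.

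Two recent results are close to this question. Hyde, Skipper and Zaremsky \cite{HSZ} proved that $F_{2,3}$ does not embed into $V$. Fournier-Facio, Sauer and Schesler \cite{FSS} proved that the Brin--Thompson groups $nV$, which act piecewise affinely in dimension $n$, have Property~T for large $n$. By \cite{CFW}, these Kazhdan groups cannot be found in the 1-dimensional piecewise groups.

\subsection{Results}

\begin{thm}\label{t_main}
Each of the groups $\Diff_c^\infty(\R)$ and $F_{2,3}$ has an infinite rigid subset.
\end{thm}

From the inclusions and the facts listed above, we deduce:

\begin{cor}
None of the following groups has the Haagerup Property: $F_{2,3}$, $\PL([0,1])$, Monod's group, and $\Diff^r([0,1])$, $\Diff^r(\R/\Z)$ for $r\le\infty$. Each of them has a finitely generated subgroup with no metrically proper isometric action on a Hilbert space.\qed
\end{cor}

For rational slopes, we find that Farley's results cannot be extended.

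\begin{thm}\label{t_slopes}
Let $P$ be a subgroup of $\Q_{>0}$. Then $F_P$ has the Haagerup Property if and only if $P$ is generated by an integer.
\end{thm}

For instance, it fails for $P=\langle 3/2\rangle$.

The idea of \cite{CFW} is that a piecewise affine group acts partially, by affine maps, away from the singularities, and that rigidity, applied to the globalization of this partial action, bounds the singularities. We apply it to subsets rather than subgroups. It tells us where rigid subsets can be: their elements have a bounded number of singularities, of finitely many types, so that the only freedom left is to slide the singularities along the affine line. In $F_{2,3}$ it turns out that partial actions provide all the restrictions there are.

\begin{thm}\label{t_subsets}
A subset $X$ of $F_{2,3}$ is rigid if and only if the elements of $X$ have a bounded number of breakpoints, their slopes range over a finite set, and their breakpoints lie in a fixed compact subset of $\mathopen]0,1\mathclose[$.
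\end{thm}

The powers of a nontrivial element have infinitely many slopes at the left end of its support. Hence $F_{2,3}$ has no nontrivial rigid subgroup, and subsets are really needed here. (The first groups without the Haagerup Property and without infinite rigid subgroups are due to Cornulier; see \cite{Crel}.) On the circle, the regularization theorem of \cite{Cmain} shows that an infinite rigid subgroup of $T_{2,3}$ is conjugate to a group of automorphisms of an affinely modeled circle. Such subgroups do exist.

\begin{thm}\label{t_rot}
The group of rotations $\Z[1/6]/\Z$ is rigid in $T_{2,3}$ and in $\Diff^\infty(\R/\Z)$.
\end{thm}

All these results come from Theorem \ref{slide}, which says that sliding a fixed element by the numbers in a bounded subset of $\Z[1/q]$ produces a rigid subset, provided the group has a slope $p/q>1$ at its disposal. Here is the outline. Given an almost invariant vector, we look for the first $n$ such that sliding by multiples of $q^{-n}$ moves it substantially. Dilating by $p/q$ shows that no particular $n$ can be this threshold. On the other hand, a maximal inequality allows us to measure the threshold inside any small interval. Together, these facts force the values measured in disjoint intervals to be strictly monotone along the line. We rule this out by adapting the recursive coloring from OpenAI's proof \cite{OAI} that $F$ is not amenable.

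\section{Main tools and auxiliary results}

We begin with the principle taken from \cite{CFW}, in a measured form. A partial action of $\Gamma$ on a set $Y$, in the sense of Exel \cite{Exel}, consists of bijections $\alpha(g):D_g\to D_{g^{-1}}$ between subsets of $Y$, such that $\alpha(1)=\mathrm{id}_Y$, $\alpha(g^{-1})=\alpha(g)^{-1}$, and $\alpha(gh)$ extends $\alpha(g)\alpha(h)$.

\begin{prop}\label{p_partial}
Let a countable group $\Gamma$ act partially on a measure space $(Y,\mu)$, by measure-preserving bijections between measurable subsets. If the function $g\mapsto\mu(Y\smallsetminus D_g)$ takes finite values, then it is bounded on every rigid subset.
\end{prop}
\begin{proof}
Let $\hat Y$ be the universal globalization (see \cite[\S 2]{CFW}). It is a $\Gamma$-set covered by the translates of $Y$, it induces the given partial action, and $D_g=Y\cap g^{-1}Y$. The translates of $\mu$ agree on overlaps, so they define an invariant measure on $\hat Y$. Then $\mu(Y\smallsetminus D_g)+\mu(Y\smallsetminus D_{g^{-1}})=\|1_Y-1_{gY}\|_2^2$ is a conditionally negative definite function of $g$.
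\end{proof}

The next tool is a maximal inequality, in the tradition of Lance \cite{Lan} and Junge \cite{Jun}, and it is likewise obtained by duality. The point is that we need an increasing sequence of majorants, each controlled at its own level.

Let $\A$ be a unital $C^*$-algebra and $\Omega$ a finite set, with partitions $\mathcal{P}_0,\dots,\mathcal{P}_L$, each coarser than the previous one. On the $C^*$-algebra $\A^\Omega$, let $E_n$ be the operator of averaging over the blocks of $\mathcal{P}_n$.

\begin{prop}\label{p_max}
Let $\delta>0$ and $K=e^{4/\delta}$. For every $a\in\A^\Omega$ with $0\le a\le 1$, there exist $0\le\beta_0\le\dots\le\beta_L$ in $\A^\Omega$ such that, for all $n$,
\[E_na\le\beta_n\qquad\text{and}\qquad E_n\beta_n\le\delta+KE_na.\]
\end{prop}

The proof uses Araki's relative entropy $S(\varphi,\omega)$ of two positive functionals on a unital $C^*$-algebra. For density matrices it is $\mathrm{tr}\,\varphi(\log\varphi-\log\omega)$. We need the following standard properties, for which see \cite{Ara} and \cite[Chap.~5]{OP}:
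\begin{enumerate}
\item[(S1)] $S(\varphi,\varphi)=0$; $S(\varphi,\omega)\ge\varphi(1)-\omega(1)$; and $S(\varphi,\omega)$ is finite if $\varphi$ is bounded above by a multiple of $\omega$;
\item[(S2)] $S(\varphi,\omega)\ge S(\varphi,\omega')$ if $\omega\le\omega'$;
\item[(S3)] $S(\varphi+\varphi',\omega+\omega')\le S(\varphi,\omega)+S(\varphi',\omega')$;
\item[(S4)] $S(\varphi\circ\alpha,\omega\circ\alpha)\le S(\varphi,\omega)$ if $\alpha$ is unital and completely positive;
\item[(S5)] (Donald's identity) if $\varphi=\varphi_1+\varphi_2$, then
\[S(\varphi_1,\omega)+S(\varphi_2,\omega)=S(\varphi,\omega)+S(\varphi_1,\varphi)+S(\varphi_2,\varphi).\]
\end{enumerate}
For $\omega\le\omega'$, and $\varphi$ bounded above by a multiple of $\omega$, set
\[\ell(\varphi;\omega,\omega')=S(\varphi,\omega)-S(\varphi,\omega').\]
By (S2), this is non-negative and non-decreasing in $\omega'$. By (S5), it is additive in $\varphi$, hence non-decreasing in $\varphi$. By (S1), we have $\ell(\omega;\omega,\omega')\le\omega'(1)-\omega(1)$.

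\begin{proof}[Proof of Proposition \ref{p_max}]
As $(\beta_n)$ ranges over all non-decreasing sequences of positive elements, the tuples $(\beta_n-E_na,\ \delta+KE_na-E_n\beta_n)_{0\le n\le L}$ form a convex set. Suppose that it misses the positive cone. This cone has nonempty interior among self-adjoint tuples, so by the Hahn--Banach theorem there are positive functionals $\varphi_n,\omega_n$ on $\A^\Omega$, not all zero, such that
\[\sum_n\varphi_n(\beta_n-E_na)+\sum_n\omega_n(\delta+KE_na-E_n\beta_n)\le 0\]
for all such $(\beta_n)$. We can replace $\omega_n$ with $\omega_n\circ E_n$. Define
\[W_m=\sum_{n\ge m}\omega_n,\qquad\Phi_m=\sum_{n\ge m}\varphi_n,\qquad Y_m=W_m+\sum_{n\ge m}\varphi_n\circ E_n,\]
all of them zero for $m=L+1$. Both $W_m$ and $Y_m$ are $E_m$-invariant. Taking $\beta_n=0$ for $n<m$, and $\beta_n$ equal to a large multiple of a given positive element for $n\ge m$, we get $\Phi_m\le W_m$. In particular $W_0\neq 0$, and $\varphi_n\circ E_n\le W_n$, so that $W_m\le Y_m\le(L+2)W_m$. Taking all $\beta_n=0$, we get
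\begin{equation}\label{e_dual}
\delta W_0(1)+KW_0(a)\le Y_0(a).
\end{equation}

We claim that $S(Y_0,W_0)\le 3W_0(1)$. Write $\ell_m=\ell(\,\cdot\,;W_m,Y_m)$. The operator $E_m$ is the average of the finite group of automorphisms that permute the points inside each block of $\mathcal{P}_m$. This group preserves $W_m$ and $Y_m$, hence preserves $\ell_m$. By additivity, $\ell_m(\varphi_m\circ E_m)=\ell_m(\varphi_m)$. Put $Y'=Y_{m+1}+\omega_m=Y_m-\varphi_m\circ E_m$. Using (S3) and (S1), we obtain
\begin{align*}
S(Y_m,W_m)=\ell_m(Y_m)&=\ell_m(\varphi_m)+S(Y',W_m)-S(Y',Y_m)\\
&\le\ell_m(\varphi_m)+S(Y_{m+1},W_{m+1})+\varphi_m(1).
\end{align*}
Therefore $S(Y_0,W_0)\le\sum_m\ell_m(\varphi_m)+W_0(1)$. Next, with the convention $W_{-1}=Y_0$,
\[\ell_m(\varphi_m)\le\ell(\varphi_m;W_m,Y_0)=\sum_{k=0}^m\ell(\varphi_m;W_k,W_{k-1}).\]
We sum over $m$ and use $\Phi_k\le W_k$:
\[\sum_m\ell_m(\varphi_m)\le\sum_{k=0}^L\ell(\Phi_k;W_k,W_{k-1})\le\sum_{k=0}^L\big(W_{k-1}(1)-W_k(1)\big)\le Y_0(1).\]
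As $Y_0(1)\le 2W_0(1)$, the claim follows.

Finally apply (S4) to the map $\mathbf{C}^2\to\A^\Omega$, $(x,y)\mapsto xa+y(1-a)$. Since $Y_0\ge W_0$, the term corresponding to $1-a$ is non-negative, and so
\[Y_0(a)\log\big(Y_0(a)/W_0(a)\big)\le 3W_0(1).\]
By (\ref{e_dual}), the left-hand side is at least $\delta W_0(1)\log K=4W_0(1)$, a contradiction.
\end{proof}

We now come to groups acting on the line. For compact intervals, $I<J$ means $\max I<\min J$. Write $\tau_t(x)=x+t$, and $g_t=\tau_tg\tau_t^{-1}$ for a homeomorphism $g$.

\begin{defn}
Let $\Lambda$ be a group of increasing affine maps of $\R$. A group $G$ of compactly supported homeomorphisms of $\R$ \emph{interpolates} $\Lambda$ if, for all compact intervals $I_1<\dots<I_r$ and all $\gamma_1,\dots,\gamma_r\in\Lambda$ with $\gamma_1I_1<\dots<\gamma_rI_r$, some element of $G$ coincides with $\gamma_i$ on $I_i$ for every $i$.
\end{defn}

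Until the end of this section, $G$ is a countable group interpolating $\Lambda$, and $\Lambda$ contains a nontrivial dilation and a dense group of translations including $\Z$.

Let $\A$ be the full $C^*$-algebra of $G$. For a compact interval $I$, let $\A_I$ be the closed span of the elements of $G$ supported in $I$. The algebras of disjoint intervals commute. If $h\in G$ coincides with $\gamma\in\Lambda$ on $I$, then $h$ and $\gamma$ conjugate the elements supported in $I$ in the same way. So $\Lambda$ normalizes $G$ and acts on $\A$, and $\gamma\cdot y=hyh^{-1}$ for $y\in\A_I$.

Fix a non-principal ultrafilter $\U$ on $\N$. Sequences are indexed by $j$, limits in $j$ are taken along $\U$, and sequences that agree $\U$-almost everywhere are identified. Let $H$ be a unitary representation of $G$, let $\HH$ be its Hilbert ultrapower, and let $\HH_0\subset\HH$ be the subspace of $G$-fixed vectors. Bounded sequences in $\A$ act on $\HH$. Since $G$ is countable and $H$ can be a direct sum, the definition of rigidity gives the following criterion:
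\begin{itemize}
\item[($\ast$)] a subset $X\subset G$ is rigid if, for every $H$, every sequence in $X$ fixes $\HH_0$ pointwise.
\end{itemize}

Call a bounded sequence $y=(y_j)$ \emph{local} if all its terms lie in a single $\A_I$. Denote by $\bar y$ its compression to $\HH_0$, so that $\langle\bar y\xi,\eta\rangle=\langle y\xi,\eta\rangle$ for $\xi,\eta\in\HH_0$. The next lemma is the classical clustering argument for asymptotically abelian systems; compare \cite{Sto}.

\begin{lem}\label{l_cluster}
Let $y,z$ be local. Then $\overline{\gamma\cdot y}=\bar y$ for $\gamma\in\Lambda$. If $y$ and $z$ are local in disjoint intervals, then $\overline{yz}=\bar y\bar z$. The compressions of local sequences generate a commutative $C^*$-algebra.
\end{lem}
\begin{proof}
The first assertion holds because $\gamma\cdot y$ is conjugate to $y$ by an element of $G$. Let $y,z$ be local in $I,J$ with $I<J$, and let $\xi,\eta\in\HH_0$. Each element of $G$ commutes with $\tau_i\cdot z$ for large $i\in\N$. So every weak cluster point of $(\tau_i\cdot z)\xi$, as $i\to\infty$, lies in $\HH_0$. All these vectors project to $\bar z\xi$, hence they converge weakly to $\bar z\xi$. An element of $G$ equal to the identity on $I$ and to $\tau_i$ on $J$ conjugates $yz$ to $y(\tau_i\cdot z)$. Thus
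\[\langle yz\xi,\eta\rangle=\lim_{i\to\infty}\langle y(\tau_i\cdot z)\xi,\eta\rangle=\langle\bar y\bar z\xi,\eta\rangle.\]
Sending $y$ to $-\infty$ instead gives $\overline{zy}=\bar z\bar y$. As $yz=zy$, the compressions commute. By the first assertion they commute for arbitrary local $y,z$, and compression preserves adjoints.
\end{proof}

\begin{war}
Compression is not multiplicative on sequences that are local in the same interval. In particular, the compression of a sequence of group elements is a normal contraction which need not be unitary.
\end{war}

A \emph{measurement} is a finite sequence $(m_0,\dots,m_M)$ of positive elements of $\A_{[0,1]}$ with sum~$1$. A \emph{standard interval} is an interval $J=\gamma[0,1]$ with $\gamma\in\Lambda$; for $y\in\A_{[0,1]}$ we write $y^J=\gamma\cdot y$. Given a measurement, a unit vector $\eta\in H$, and pairwise disjoint standard intervals $J_1,\dots,J_r$, we get integer-valued random variables $N(J_1),\dots,N(J_r)$, with joint law
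\[\PP\big(N(J_1)=n_1,\dots,N(J_r)=n_r\big)=\langle m_{n_1}^{J_1}\cdots m_{n_r}^{J_r}\eta,\eta\rangle.\]
Now take a sequence of measurements, with $M=M_j$ possibly unbounded, and a sequence of unit vectors $\xi_j$ defining an element of $\HH_0$. Write $\PP_j$ and $\EE_j$ for the corresponding probability and expectation. Since $G$ interpolates $\Lambda$, the limit in $j$ of the probability of an event concerning $N(J_1),\dots,N(J_r)$ depends on the intervals only through their order on the line.

The next proposition says that the outcomes cannot be monotone along the line with probability close to~$1$. Its proof is the argument of \cite{OAI}. The only new point is the reason why the recursion stops: there it is the finiteness of a partition, and here it is the descent of the measured integers.

\begin{prop}\label{p_descent}
There is an absolute constant $\theta_0>0$ such that, in this setting, for standard intervals $J_1<J_2<J_3$,
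\[\lim_j\PP_j\big(N(J_2)\ge\max(N(J_1),N(J_3))\big)\ge\theta_0.\]
\end{prop}
\begin{proof}
Call this limit $\theta$. By Benyamini and Sternfeld \cite{BeS}, the closed unit ball of an infinite-dimensional real Hilbert space has a $C$-Lipschitz self-map $f$, for some $C$, such that $|f(x)-x|\ge\delta$ for all $x$ and some $\delta>0$. Fix an integer $D\ge 2$ with $C\sqrt{8/D}\le\delta/2$.

Choose $\gamma_0,\dots,\gamma_{D+1}\in\Lambda$ such that the intervals $\gamma_0[0,1]<\dots<\gamma_{D+1}[0,1]$ lie in $[0,1]$. For a word $w=i_1\dots i_k$ in the letters $1,\dots,D$, put $\gamma_w=\gamma_{i_1}\cdots\gamma_{i_k}$ and
\[I_w=\gamma_w[0,1],\qquad I_w^-=\gamma_w\gamma_0[0,1],\qquad I_w^+=\gamma_w\gamma_{D+1}[0,1].\]
The intervals $I_w^\pm$ are pairwise disjoint. Let $\rho_w=\max(N(I_w^-),N(I_w^+))$. By induction on the integer $\rho_w$, define a random point of the ball by
\[v_w=f\Big(\frac1D\sum_{i=1}^Dv_{wi}\Big)\ \text{ if }\rho_{wi}<\rho_w\text{ for all }i,\qquad v_w=0\ \text{ otherwise}.\]
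For each $j$, the point $v_w$ is a function of the finitely many variables $N(I^\pm_{ww'})$ with $w'$ of length at most $M_j+1$, and this function does not depend on $w$.

If $I_w<I_{w'}$, then $\EE_j\langle v_w,v_{w'}\rangle=\langle y_j\xi_j,\xi_j\rangle$ for an element $y_j\in\A$ of norm at most $1$, built from the measurement. An element of $G$ equal to $\gamma_1\gamma_w^{-1}$ on $I_w$ and to $\gamma_2\gamma_{w'}^{-1}$ on $I_{w'}$ conjugates $y_j$ to the element associated with the pair of words $(1,2)$, for every $j$. Hence $\lim_j\EE_j\langle v_w,v_{w'}\rangle$ takes the same value $\kappa$ whenever $I_w$ and $I_{w'}$ are disjoint.

Let $z=\frac1D\sum_iv_i$ and $z_i=\frac1D\sum_kv_{ik}$. Each of $\langle z,z\rangle$, $\langle z,z_i\rangle$, $\langle z_i,z_i\rangle$ is a mean of $D^2$ scalar products, all but $D$ of which involve disjoint intervals. So its limit expectation is within $2/D$ of $\kappa$, and $\lim_j\EE_j|z-z_i|^2\le 8/D$.

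Since $I_i^-<I_{ik}^\pm<I_i^+$, the event that $\rho_{ik}<\rho_i$ for all $i,k$ has limit probability at least $1-2D^2\theta$. On this event $z=\frac1D\sum_if(z_i)$, so
\[\delta\le|z-f(z)|\le\frac CD\sum_i|z_i-z|.\]
Taking expectations gives $\delta(1-2D^2\theta)\le\delta/2$, that is, $\theta\ge 1/(4D^2)$.
\end{proof}

\section{Sliding theorem and proofs}

Let $p>q\ge2$ be coprime integers and $\lambda=p/q$. Let $\Lambda_\lambda$ be the group of maps $x\mapsto\lambda^mx+t$, with $m\in\Z$ and $t\in\Z[1/pq]$.

\begin{thm}\label{slide}
Let $G$ interpolate $\Lambda_\lambda$. For every $g\in G$ and every bounded subset $B$ of $\Z[1/q]$, the subset $\{g_t:t\in B\}$ is rigid in $G$.
\end{thm}

Interpolation only has to be checked on intervals with rational endpoints. So, passing to a subgroup containing $g$, we can assume that $G$ is countable. We fix $H$ and keep the notation of the previous section, with $\Lambda=\Lambda_\lambda$.

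Write $A_n=q^{-n}\Z$ and $\Omega_n=A_n\cap[0,1\mathclose[$. Choose $u\in G$ with $u(x)=\lambda x$ on $[-3,3]$. A direct computation gives
\begin{equation}\label{e_trans}
uu_t^{-1}(x)=x+(\lambda-1)t\qquad\text{for }|t|\le1,\ |x|\le\lambda.
\end{equation}
Define elements of $\A$, between $0$ and $1$, by
\[a_t=\tfrac14(u_t-1)^*(u_t-1),\qquad x_n=\mean_{v,v'\in\Omega_n}a_{v-v'}.\]
For a sequence $n=(n_j)$ in $\N$, let $X_n$ be the compression of the local sequence $(x_{n_j})$. Let $Z_n$ be the projection of $\HH_0$ onto the orthogonal complement of $\ker X_n$. Note that $Z_0=0$. Say that a sequence $s=(s_j)$ has \emph{level} $n$ if it is bounded and $s_j\in A_{n_j}$ for all $j$.

The slope $\lambda$ expands both the real scale and the denominators. This is used in the following lemma, which gains one level.

\begin{lem}\label{l_trans}
Let $s$ have level $n+1$, let $I$ be a compact interval, and let $\xi\in\HH_0$. There is a sequence $\sigma=(\sigma_j)$ in $G$ such that $\sigma_j=\tau_{s_j}$ on $I$ and $\|\sigma\xi-\xi\|\le4\langle X_n\xi,\xi\rangle^{1/2}$.
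\end{lem}
\begin{proof}
Choose $m\ge0$ with $I\subset[-\lambda^m,\lambda^m]$, and let $c=\lambda^m(\lambda-1)=p^m(p-q)/q^{m+1}$. The numerator is coprime to $q$, so $\Z+cA_k=A_{k+m+1}$ for all $k\ge0$. Hence $s_j\in\Z+ct$ for some $t\in A_{n_j}$.

For $v,v'\in\Omega_{n_j}$, let $w\in\Omega_{n_j}$ be congruent to $t+v'$ modulo $1$. Put $t'=v-v'$ and $t''=w-v$, so that $t'+t''\equiv t$ modulo $1$. When $(v,v')$ is uniformly distributed, so is $(w,v)$. By the Cauchy--Schwarz inequality, we can therefore choose $v,v'$ such that
\[\|u_{t'}\xi_j-\xi_j\|+\|u_{t''}\xi_j-\xi_j\|\le4\langle x_{n_j}\xi_j,\xi_j\rangle^{1/2}.\]
The numbers $r_j=s_j-c(t'+t'')$ are bounded and lie in $\Z+c\Z=A_{m+1}$, so they take finitely many values. Choose $h\in G$ equal to $x\mapsto\lambda^{-m}x$ on $I$. Choose $h_j\in G$, depending only on $r_j$, equal to $x\mapsto\lambda^mx+r_j$ on $[-2\lambda,2\lambda]$. By (\ref{e_trans}),
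\[\sigma_j=h_j\,uu_{t''}^{-1}\,uu_{t'}^{-1}\,h\]
coincides with $\tau_{s_j}$ on $I$. The sequence $(h_j)$ is constant along $\U$. So it fixes $\xi$, as do $h$ and $u$, and the estimate follows.
\end{proof}

\begin{lem}\label{l_gap}
Let $n$ be a sequence in $\N$.
\begin{enumerate}
\item\label{g1} If $\xi\in\ker X_n$ and $s$ has level $n+1$, then $g_s\xi=\xi$ for all $g\in G$, and $\langle(\tau_s\cdot y)\xi,\xi\rangle=\langle y\xi,\xi\rangle$ for all local $y$.
\item\label{g2} $Z_{n+1}=Z_n$.
\item\label{g3} $X_n\ge Z_n/64$.
\end{enumerate}
\end{lem}
\begin{proof}
In Lemma \ref{l_trans}, if $I$ is large enough then $g_s=\sigma g\sigma^{-1}$ and $\tau_s\cdot y=\sigma y\sigma^{-1}$. This gives (\ref{g1}).

Conversely, if $\xi\in\HH_0$ is fixed by $u_s$ for all $s$ of level $n$, then $X_n\xi=0$: take for $s_j$ a point of $A_{n_j}\cap[-1,1]$ maximizing $\|u_{s_j}\xi_j-\xi_j\|$. With (\ref{g1}), this gives both inclusions between $\ker X_n$ and $\ker X_{n+1}$, hence (\ref{g2}).

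For $g\in G$, $s$ of level $n$ and any $\xi\in\HH_0$, Lemma \ref{l_trans} gives $\|g_s\xi-\xi\|^2\le64\langle X_n\xi,\xi\rangle$. In other words,
\[1-\operatorname{Re}\overline{g_s}\le32X_n.\]
Apply this to $g=u_Mu_{2M}\cdots u_{kM}$, where $M$ is an integer large enough for the sequences $u_{iM+s}$ to be local in disjoint intervals. By Lemma \ref{l_cluster}, $\overline{g_s}=(\overline{u_s})^k$. So, on the spectral subspace $\HH_1$ of $X_n$ associated with $[0,1/64]$, the normal contraction $\overline{u_s}$ satisfies $\operatorname{Re}(\overline{u_s})^k\ge1/2$ for all $k\ge1$. The only complex number of modulus at most $1$ whose powers all have real part at least $1/2$ is $1$, as one sees by taking Ces\`aro means. Thus $\overline{u_s}=1$ on $\HH_1$, and hence $u_s$ fixes $\HH_1$. This holds for all $s$ of level $n$, so $\HH_1=\ker X_n$, proving (\ref{g3}).
\end{proof}

The elements $x_n$ need not commute or increase with $n$, so they do not define a measurement. The maximal inequality repairs this.

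\begin{lem}\label{l_mono}
For every $\eps>0$ there are elements $0\le b_{0,L}\le\dots\le b_{L,L}\le1$ of $\A_{[0,1]}$, for $L\in\N$, such that $\|\overline{b_{n,L}}-Z_n\|\le\eps$ for all sequences $n\le L$ in $\N$.
\end{lem}
\begin{proof}
Choose $k$ with $(127/128)^k\le\eps$, and let $\delta=\eps/k$. Let $I$ be a compact interval containing the supports of all $u_t$ with $0\le t\le1$. For an integer $L$, apply Proposition \ref{p_max} to the algebra $\A_I$, the set $\Omega_L$, its partitions into classes modulo $A_n$, and the function $t\mapsto a_t$. We get elements $\beta_n(t)\in\A_I$. The function $\chi(x)=x/(1+x)$ is operator monotone on $\R_{\ge0}$, with $\chi(x)\le x$, and $\chi(x)\ge x/2$ on $[0,1]$. Define
\[c_{n,L}=\mean_{t\in\Omega_L}\ \tau_{-t}\cdot\chi(\beta_n(t)).\]
These elements lie between $0$ and $1$, increase with $n$, and belong to the algebra of a fixed interval.

Write $t\in\Omega_L$ as $r+v$, with $r\in A_L\cap[0,q^{-n}\mathclose[$ and $v\in\Omega_n$. Then $\beta_n(t)\ge\mean_{v'\in\Omega_n}a_{r+v'}$, whence $c_{n,L}\ge x_n/2$. On the other hand, with $y_{r,v}=\tau_{-r}\cdot\chi(\beta_n(r+v))$, we have
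\[c_{n,L}=\mean_{r,v}\ \tau_{-v}\cdot y_{r,v},\qquad\mean_v\ y_{r,v}\le\delta+K\mean_v\ a_v.\]

Now let $n\le L$ be sequences, and let $\bar c$ be the compression of $c_{n,L}$. By Lemma \ref{l_gap}(\ref{g3}), $\bar c\ge Z_n/128$. Let $\xi\in\ker X_n$. Applying Lemma \ref{l_gap}(\ref{g1}) to sequences that realize the maxima, we get
\[\lim_j\max_{r,v}|\langle(\tau_{-v}\cdot y_{r,v}-y_{r,v})\xi_j,\xi_j\rangle|=0,\qquad\lim_j\max_v\|a_v\xi_j\|=0.\]
Hence $\langle\bar c\,\xi,\xi\rangle\le\delta\|\xi\|^2$. Recall that $\bar c$ commutes with $Z_n$.

Choose $\gamma_1,\dots,\gamma_k\in\Lambda$ mapping the fixed interval above to disjoint subintervals of $[0,1]$, and put $b_{n,L}=1-\prod_i(1-\gamma_i\cdot c_{n,L})$. The factors lie in commuting algebras, so $b_{n,L}$ lies between $0$ and $1$ and increases with $n$. By Lemma \ref{l_cluster}, its compression is $1-(1-\bar c)^k$. This is at most $k\delta=\eps$ on the kernel of $Z_n$, and at least $1-\eps$ on its range.
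\end{proof}

\begin{proof}[Proof of Theorem \ref{slide}]
Every sequence in $B$ has level $L$ for some sequence $L$. So, by ($\ast$) and Lemma \ref{l_gap}(\ref{g1}), it is enough to show that $Z_L=0$ for all $L$. Fix $0<\eps<\theta_0/6$, take $b_{n,L}$ as in Lemma \ref{l_mono}, and put $b_{-1,L}=0$.

Let $J',J''$ be disjoint standard intervals. We claim that there are a finite subset $\Sigma\subset G$ and a constant $C$ such that, for all integers $0\le n\le L$ and all $\eta\in H$,
\begin{equation}\label{e_unif}
\big\langle b_{n,L}^{J'}(1-b_{n-1,L}^{J''})\eta,\eta\big\rangle\le2\eps\|\eta\|^2+C\sum_{h\in\Sigma}\|h\eta-\eta\|^2.
\end{equation}
Otherwise, letting $\Sigma$ exhaust $G$ and $C$ tend to infinity, we find sequences $n\le L$ and a unit vector $\eta\in\HH_0$ for which the limit of the left-hand side is at least $2\eps$. By Lemma \ref{l_cluster}, this limit is $\langle\overline{b_{n,L}}(1-\overline{b_{n-1,L}})\eta,\eta\rangle$. The first factor is at most $\eps$ on the kernel of $Z_n$. If $n=0$, this kernel is all of $\HH_0$. If $n\ge1$, then $Z_n=Z_{n-1}$, so the second factor is at most $\eps$ on the range of $Z_n$. All these operators commute, so the product is at most $\eps$. This contradiction proves the claim.

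Now suppose that $Z_L\neq0$ for some sequence $L$, and let $\xi=(\xi_j)$ be a unit vector in its range, with $\|\xi_j\|=1$. Consider the sequence of measurements given by
\[m_n=b_{n,L_j}-b_{n-1,L_j}\quad(0\le n\le L_j),\qquad m_{L_j+1}=1-b_{L_j,L_j}.\]
Let $J$ be a standard interval lying to the left of both $J'$ and $J''$, or to the right of both. We show that
\begin{equation}\label{e_between}
\lim_j\PP_j\big(N(J')\le N(J)\le N(J'')\big)\le3\eps.
\end{equation}
The limit only depends on the order of the intervals. So we can move $J$ away until it is disjoint from the supports of the elements of $\Sigma$. The event $N(J)=L_j+1$ has limit probability $\langle(1-\overline{b_{L,L}})\xi,\xi\rangle\le\eps$. For $n\le L_j$, the probability that $N(J)=n$ and $N(J')\le n\le N(J'')$ is the left-hand side of (\ref{e_unif}) for the vector $\eta_n=(m_n^J)^{1/2}\xi_j$. Since $m_n^J$ commutes with each $h\in\Sigma$,
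\[\sum_n\|\eta_n\|^2\le1,\qquad\sum_n\|h\eta_n-\eta_n\|^2\le\|h\xi_j-\xi_j\|^2.\]
The last term tends to $0$. So summing (\ref{e_unif}) over $n$ gives (\ref{e_between}).

Finally, let $J_1<J_2<J_3$ be standard intervals. If $N(J_2)\ge\max(N(J_1),N(J_3))$, then $N(J_3)\le N(J_1)\le N(J_2)$ or $N(J_1)\le N(J_3)\le N(J_2)$. By (\ref{e_between}), this has limit probability at most $6\eps<\theta_0$, contradicting Proposition \ref{p_descent}.
\end{proof}

To check interpolation in piecewise affine groups, we use the criterion of Bieri and Strebel \cite[Theorem A4.1]{BiS}. Let $A\subset\R$ be a $\Z[P]$-module, and consider two compact intervals of positive length with endpoints in $A$. There is an increasing piecewise affine homeomorphism between them, with slopes in $P$ and breakpoints in $A$, if and only if their lengths are congruent modulo $\sum_{s\in P}(s-1)A$.

\begin{proof}[Proof of Theorems \ref{t_main} and \ref{t_slopes}]
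If $g\neq1$ has compact support, then the $g_t$ are pairwise distinct. So every group interpolating some $\Lambda_\lambda$ has an infinite rigid subset. This applies to $\Diff_c^\infty(\R)$.

Suppose that $P$ is not generated by an integer. Then it contains a non-integer $\lambda=p/q>1$, since otherwise it would be discrete, hence cyclic with an integer generator. Let $A=(p-q)^{-1}\Z[1/pq]$. Let $G$ be the group of compactly supported piecewise affine homeomorphisms of $\R$ with slopes in $\langle\lambda\rangle$ and breakpoints in $A$. Every $\gamma\in\Lambda_\lambda$ satisfies $\gamma(x)-x\in\Z[1/pq]=(\lambda-1)A$ for $x\in A$. Given intervals $I_i$ and maps $\gamma_i$, we can enlarge the $I_i$ slightly so that their endpoints are in $A$, and then fill in the gaps by the above criterion, using the identity far away. Thus $G$ interpolates $\Lambda_\lambda$, and some finitely generated subgroup of $G$ has an infinite rigid subset. For large $m$ and $t\in\Z[1/pq]\cap\mathopen]0,1\mathclose[$, the map $x\mapsto(p-q)\lambda^{-m}x+t$ conjugates this subgroup into $F_P$. So $F_P$ has an infinite rigid subset. This includes the case of $F_{2,3}$.

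If $P$ is generated by an integer $n\ge2$, then $F_P$ is the diagram group usually denoted by $F_n$, which has the Haagerup Property by Farley \cite{Far2}. If $P$ is trivial, so is $F_P$.
\end{proof}

Let $\Lambda_{2,3}$ be the group of maps $x\mapsto sx+t$ with $s\in\langle2,3\rangle$ and $t\in\Z[1/6]$. Let $G_{2,3}$ be the group of compactly supported piecewise affine homeomorphisms of $\R$ with slopes in $\langle 2,3\rangle$ and breakpoints in $\Z[1/6]$. It interpolates $\Lambda_{2,3}$, because the congruence condition is empty when $2\in P$.

\begin{cor}\label{c_six}
Let $G$ interpolate $\Lambda_{2,3}$. For every $g\in G$ and every bounded subset $B$ of $\Z[1/6]$, the subset $\{g_t:t\in B\}$ is rigid in $G$.
\end{cor}
\begin{proof}
Write $t\in B$ as $t'+t''$, with $t'\in\Z[1/2]$ and $t''\in\Z[1/3]$ both bounded. Let $w\in G$ be equal to $x\mapsto2x$ on a large enough interval. As in (\ref{e_trans}), the element $ww_{t'}^{-1}ww_{t''}^{-1}$ coincides with $\tau_t$ on the support of $g$, so it conjugates $g$ to $g_t$. It ranges over a rigid subset, by Theorem \ref{slide} for $\lambda=3/2$ and $\lambda=4/3$.
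\end{proof}

\begin{proof}[Proof of Theorem \ref{t_subsets}]
Suppose that $X$ is rigid. We apply Proposition \ref{p_partial} to the following partial actions of $F_{2,3}$.
\begin{itemize}
\item The one from \cite{CFW}, on $\mathopen]0,1\mathclose[$ with the counting measure, where $g$ is defined at the points near which it is affine. It bounds the number of breakpoints.
\item Let $\nu$ be the $2$-adic or the $3$-adic valuation, and agree that $g'(0^-)=1$. The group acts on $[0,1\mathclose[\times\Z$ by $g(x,k)=\big(g(x),k\pm\nu(g'(x^+)/g'(x^-))\big)$, for either choice of sign. Restrict this to a partial action on $[0,1\mathclose[\times\N$, with the counting measure. We find that the ratios $g'(x^+)/g'(x^-)$ range over a finite set, and hence so do the slopes.
\item On $\mathopen]0,1\mathclose[$ with the measure $dx/x$, declare $g$ to be defined at $x$ if it is linear on $[0,x]$. If $b$ is the first breakpoint of $g$, the complement of the domain has measure $\log(1/b)$. So the breakpoints stay away from $0$, and symmetrically from $1$.
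\end{itemize}

Conversely, suppose that $X$ satisfies the three conditions. We split $X$ into finitely many parts according to the slopes at $0$ and $1$, and multiply each part by a fixed element. This reduces us to the case where all elements of $X$ are supported in one compact subinterval of $\mathopen]0,1\mathclose[$. There is a locally dyadic piecewise affine homeomorphism $\mathopen]0,1\mathclose[\to\R$ that is the identity on this subinterval. It conjugates the group of elements of $F_{2,3}$ trivial near $0$ and $1$ onto $G=G_{2,3}$. So it is enough to check ($\ast$) for $X\subset G$.

For $s\in P=\langle2,3\rangle$, let $k^s$ be equal to the identity on $\R_{\le0}$ and to $x\mapsto sx$ on $\R_{\ge0}$. In the ultrapower of the homeomorphism group of $\R$, let $\mathcal{K}$ be the subgroup generated by the $k^s_t=(\tau_{t_j}k^s\tau_{t_j}^{-1})_j$. Here $s\in P$, and $t$ lies in the group $\mathcal{B}$ of bounded sequences in $\Z[1/6]$, modulo $\U$. Taking germs at $+\infty$ maps $\mathcal{K}$ onto $\mathcal{B}\rtimes P$; let $\mathcal{G}$ be the kernel. Its elements are sequences in $G$ with uniformly bounded supports. An element of $G$ with breakpoints $t_1<\dots<t_m$ is a product $k^{s_1}_{t_1}\cdots k^{s_m}_{t_m}$, where $s_i$ is the ratio of the slopes at $t_i$. So every sequence in $X$ belongs to $\mathcal{G}$. We show that $[\mathcal{G},\mathcal{G}]$ fixes $\HH_0$, and then that $\mathcal{G}$ is perfect.

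Write $f\in\mathcal{G}$ as a product of elements $k^s_t$. Replace each $k^s$ with an element of $G$ that agrees with it on a large left half-line. By Corollary \ref{c_six}, the resulting product fixes $\HH_0$. It has the form $fe$, where $e$ is supported in a compact interval independent of $j$, which we can push as far to the right as we wish. Given $f,f'\in\mathcal{G}$, choose $e$ beyond the supports of $f$ and $f'$, and $e'$ beyond that of $e$. Then $[f,f']=[fe,f'e']$, which fixes $\HH_0$.

Let $C=\mathcal{G}/[\mathcal{G},\mathcal{G}]$ and $Q=\mathcal{K}/[\mathcal{G},\mathcal{G}]$. A generator $k^s_t$ conjugates a given $f\in\mathcal{G}$ in the same way as a suitable replacement as above, and this replacement lies in $\mathcal{G}$. So $C$ is central in $Q$. Let $\tilde{\mathcal{B}}$ be the preimage of $\mathcal{B}$ in $Q$. Commutators in $\tilde{\mathcal{B}}$ define a biadditive map $\pi:\mathcal{B}\times\mathcal{B}\to C$, invariant under multiplication of both variables by $2$ or by $3$. Thus $4\pi=9\pi=\pi$, so $\pi=0$ and $\tilde{\mathcal{B}}$ is abelian.

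Let $d$ be the image in $Q$ of $k^s$ for $s=2$. The endomorphism $x\mapsto dxd^{-1}x^{-1}$ of $\tilde{\mathcal{B}}$ kills $C$ and induces the identity of $\mathcal{B}$. So its image $\mathcal{M}$ is a complement of $C$ in $\tilde{\mathcal{B}}$. The $k^s$ form a copy of $P$ and commute with $d$, so $\mathcal{M}$ is normal in $Q$, and $Q/\mathcal{M}=C\times P$ is abelian. Now every generator $k^s_t$ is conjugate to $k^s$ in $\mathcal{K}$: for $s'=2$ and a large integer $M$, the element $k^{s'}_{-M}(k^{s'}_{t-M})^{-1}$ equals $\tau_t$ on $\R_{\ge0}$. Hence $C\times P$ is generated by $P$, and $C$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_rot}]
Let $\Gamma$ be $T_{2,3}$ or the group of orientation-preserving $C^\infty$ diffeomorphisms of $\R/\Z$. Let $R_t$ be the rotation by $t\in\Z[1/6]$. Call $g\in\Gamma$ small if it is the identity near some point $z\in\Z[1/6]/\Z$. The group of elements trivial near $z$ is conjugate to $G_{2,3}$ or to $\Diff^\infty_c(\R)$, by a chart of the complement of $z$ that is isometric near the support of $g$. By Corollary \ref{c_six}, the $R_tgR_t^{-1}$ with $t$ close to $0$ form a rigid subset. Conjugating by finitely many rotations, we get the same conclusion with $t$ unrestricted.

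Let $B=\Z[1/6]\cap[-\eps,\eps]$, with $\eps>0$ small. In the group of all maps $B\to\Gamma$, let $\mathcal{R}$ be the subgroup of maps valued in $\{R_t:t\in\Z[1/6]\}$. Let $\mathcal{N}$ be the subgroup generated by the $\mathcal{R}$-conjugates of the constant maps with small value. Every element of $\mathcal{N}$ has a rigid image.

Choose $g\in\Gamma$ supported in $[-1/4,1/4]$, with $g(x)=2x$ near $0$. As in (\ref{e_trans}), the commutator $[g,R_t]=gR_tg^{-1}R_t^{-1}$ agrees with $R_t$ near $0$. So, for $\eps$ small enough, $w(t)=R_t[g,R_t]^{-1}$ is supported in a compact subinterval $I$ of $\mathopen]0,1\mathclose[$ independent of $t\in B$. Choose small elements $h_0,h_1$ equal on $I$ to $x\mapsto x/2$ and $x\mapsto(x+1)/2$ respectively. Let $\tilde g$ be the lift of $g$ fixing $0$ under the double covering $x\mapsto 2x$; it is a small element of $\Gamma$. Then
\[R_{t/2}[\tilde g,R_{t/2}]^{-1}=h_0w(t)h_0^{-1}\,h_1w(t)h_1^{-1},\]
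because both sides are the lift of $w(t)$ fixing $0$. In the quotient $\mathcal{R}\mathcal{N}/\mathcal{N}$, this identifies the maps $t\mapsto R_{t/2}$ and $t\mapsto R_{2t}$. So $t\mapsto R_{3t/2}$ belongs to $\mathcal{N}$. Thus the rotations by elements of $\Z[1/6]$ close to $0$ form a rigid subset, and finitely many translates of this subset cover $\Z[1/6]/\Z$.
\end{proof}

The proof of Theorem \ref{slide} relies on elements with disjoint supports. So it leaves open whether the group of real-analytic diffeomorphisms of the circle has the Haagerup Property.

\begin{thebibliography}{CCJJV}

\bibitem[Ar]{Ara} H. Araki. Relative entropy for states of von Neumann algebras II. Publ. RIMS 13 (1977), 173--192.

\bibitem[BeS]{BeS} Y. Benyamini, Y. Sternfeld. Spheres in infinite-dimensional normed spaces are Lipschitz contractible. Proc. Amer. Math. Soc. 88 (1983), 439--445.

\bibitem[BiS]{BiS} R. Bieri, R. Strebel. On groups of PL-homeomorphisms of the real line. Math. Surveys Monogr. 215, Amer. Math. Soc., 2016.

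\bibitem[BrS]{BrS} M. Brin, C. Squier. Groups of piecewise linear homeomorphisms of the real line. Invent. Math. 79 (1985), 485--498.

\bibitem[CCJJV]{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg, A. Valette. Groups with the Haagerup property. Progr. Math. 197, Birkh\"auser, 2001.

\bibitem[C1]{Crel} Y. Cornulier. Relative Kazhdan Property. Ann. Sci. \'Ecole Norm. Sup. 39 (2006), 301--333.

\bibitem[C2]{Cmain} Y. Cornulier. Commensurating actions for groups of piecewise continuous transformations. arXiv:1803.08572.

\bibitem[C3]{CFW} Y. Cornulier. Property FW and 1-dimensional piecewise groups. arXiv preprint, 2020.

\bibitem[Ex]{Exel} R. Exel. Partial actions of groups and actions of inverse semigroups. Proc. Amer. Math. Soc. 126 (1998), 3481--3494.

\bibitem[F1]{Far1} D. Farley. Proper isometric actions of Thompson's groups on Hilbert space. Int. Math. Res. Not. 2003, no. 45, 2409--2414.

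\bibitem[F2]{Far2} D. Farley. Finiteness and CAT(0) properties of diagram groups. Topology 42 (2003), 1065--1082.

\bibitem[FSS]{FSS} F. Fournier-Facio, R. Sauer, E. Schesler. Higher Brin--Thompson groups are Kazhdan. arXiv:2610.09524.

\bibitem[GHW]{GHW} E. Guentner, N. Higson, S. Weinberger. The Novikov conjecture for linear groups. Publ. Math. IH\'ES 101 (2005), 243--268.

\bibitem[HSZ]{HSZ} J. Hyde, R. Skipper, M. Zaremsky. Action graphs, semiconjugacy, and non-embedding in Thompson's group $V$. arXiv:2605.20564.

\bibitem[Ju]{Jun} M. Junge. Doob's inequality for non-commutative martingales. J. Reine Angew. Math. 549 (2002), 149--190.

\bibitem[La]{Lan} E. C. Lance. Ergodic theorems for convex sets and operator algebras. Invent. Math. 37 (1976), 201--214.

\bibitem[LMT]{LMT} Y. Lodha, N. Matte Bon, M. Triestino. Property FW, differentiable structures and smoothability of singular actions. J. Topol. 13 (2020), 1119--1138.

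\bibitem[Mo]{Mon} N. Monod. Groups of piecewise projective homeomorphisms. Proc. Natl. Acad. Sci. USA 110 (2013), 4524--4527.

\bibitem[N1]{Nav} A. Navas. Actions de groupes de Kazhdan sur le cercle. Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 749--758.

\bibitem[N2]{NavB} A. Navas. Groups of circle diffeomorphisms. Univ. of Chicago Press, 2011.

\bibitem[N3]{NavQ} A. Navas. Group actions on 1-manifolds: a list of very concrete open questions. arXiv:1712.06462.

\bibitem[OP]{OP} M. Ohya, D. Petz. Quantum entropy and its use. Springer, 1993.

\bibitem[OA]{OAI} OpenAI. Thompson's group $F$ is nonamenable. Preprint, September 2026, \url{github.com/openai/math}.

\bibitem[Ste]{Ste} M. Stein. Groups of piecewise linear homeomorphisms. Trans. Amer. Math. Soc. 332 (1992), 477--514.

\bibitem[St\o]{Sto} E. St\o rmer. Symmetric states of infinite tensor products of $C^*$-algebras. J. Funct. Anal. 3 (1969), 48--68.

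\end{thebibliography}

\end{document}
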